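\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\PR}{\mathrm{Pr}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\eps}{\varepsilon}

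\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\title{Dualizability of \texorpdfstring{$(\infty,n)$}{(oo,n)}-Categories with Adjoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for all $n$, that every $(\infty,n)$-category with adjoints, possibly enriched, is $n$-dualizable in the Morita $(\infty,n+1)$-category of presentable $n$-categories. We then show that it is $(n+1)$-dualizable if and only if its mapping categories are $n$-dualizable and the unit of its centre is atomic. The main tool is a descent theorem, which lets us test the existence of iterated adjoints on representable presheaves.

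As an application we prove that every finite semisimple $n$-category over an algebraically closed field of characteristic zero, and in particular every fusion $n$-category, is fully dualizable. Through the cobordism hypothesis these results give fully extended framed topological field theories in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Field Theories and the Yoneda Lemma}
A fully extended framed {\it topological field theory} is a symmetric monoidal functor out of the $(\infty,n)$-category of framed bordisms. Such a functor contains an infinite hierarchy of coherence data, so one looks for indirect ways to construct it. Rasekh \cite{Ras} developed coCartesian fibrations, the Yoneda lemma and the Grothendieck construction for $(\infty,n)$-categories, and listed the construction of field theories first among the intended applications.

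The {\it cobordism hypothesis} \cite{BD,LurTFT} shows where the Yoneda lemma can enter. It identifies $n$-dimensional framed field theories with {\it $n$-dualizable objects}, so that the problem becomes to find such objects. For $n=1$ the Yoneda lemma provides them. The category of presheaves on any small category is dualizable, and the mapping space functor is both the evaluation and the coevaluation.

The same has long been expected in every dimension, provided that the $n$-category has adjoints. Skein theory assigns an $n$-dimensional theory to an $n$-category equipped with a strong form of duality \cite{MW,Wal}, and Ayala and Francis conjecture that adjoints suffice to define factorization homology \cite{AF}. Under finiteness assumptions the theory should extend to dimension $n+1$, as the Turaev--Viro, Crane--Yetter and Douglas--Reutter \cite{DR} state sums suggest. This leads to three questions.
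\begin{enumerate}
\item Is every $n$-category with adjoints $n$-dualizable?
\item When is it $(n+1)$-dualizable?
\item Is this always the case if it is finite semisimple?
\end{enumerate}

\subsection{First Cases of Dualizability}
Earlier work mostly concerns $\bE_k$-monoidal $m$-categories, which are $(k+m)$-categories with only one cell in each dimension below $k$.

For $m=0$, Lurie observed that every $\bE_k$-algebra should be $k$-dualizable \cite[Section 4.1]{LurTFT}, and Gwilliam and Scheimbauer proved this \cite{GS}. Lurie also proposed a criterion for $(k+1)$-dualizability. It was stated as a conjecture in \cite{BJSS} and has been established by Bustillo Vazquez \cite{BV}.

For $m=1$, Douglas, Schommer-Pries and Snyder proved that finite tensor categories are $2$-dualizable and that fusion categories in characteristic zero are $3$-dualizable \cite{DSPS}. Brochier, Jordan and Snyder proved that rigid tensor categories are $2$-dualizable, that rigid braided ones are $3$-dualizable, and that braided fusion categories in characteristic zero are $4$-dualizable \cite{BJS}. In the stable setting the role of rigidity was recognized by Ben-Zvi and Nadler \cite{BZN} and by Gaitsgory \cite{Gai}.

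For $m=2$, D\'ecoppet proved the conjecture of Douglas and Reutter that fusion $2$-categories are $4$-dualizable \cite{Dec}. In general dimensions, Gaiotto and Johnson-Freyd \cite{GJF,JF} obtain fully dualizable objects from the unit by {\it condensation}. In that approach separability is part of the input, whereas the third question asks whether it follows from semisimplicity.

The number of adjunctions to be constructed grows exponentially with the dimension. To our knowledge none of the three questions has been answered for general $n$-categories. The goal of this work is to answer all three.

\subsection{Generalizing to All Dimensions}
Let $\V$ be a presentably symmetric monoidal $\infty$-category, such as spaces, spectra or vector spaces. A {\it $\V$-$n$-category} is an $(\infty,n)$-category whose $n$-morphisms form objects of $\V$. It {\it has adjoints} if every $j$-morphism with $0<j<n$ has a left and a right adjoint.

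By taking presheaves at every level we get an object $P_n(C)$ of the symmetric monoidal $(\infty,n+1)$-category $\V_n$ of $\V$-linear {\it presentable $n$-categories}, introduced by Stefanich \cite{Ste1}. A morphism $P_n(C)\to P_n(D)$ is a bimodule, so $\V_n$ serves as the Morita category of $\V$-$n$-categories. Its definition involves a cardinal $\kappa$, which we always take large enough for the categories at hand.

\begin{mainthm}\label{thmA}
Let $n\geq 1$ and let $C$ and $D$ be $\V$-$n$-categories with adjoints.
\begin{itemize}
\item {\bf Objects:} $P_n(C)$ is $n$-dualizable, with dual $P_n(C^{\op})$ (Theorem \ref{thm:objects}).
\item {\bf Bimodules:} A morphism $M\colon P_n(C)\to P_n(D)$ is $(n-1)$-adjunctible if and only if all its values $M(x,y)$ are $(n-1)$-dualizable (Theorem \ref{thm:bimodules}).
\item {\bf Functors:} For every functor $C\to D$, the morphism $P_n(C)\to P_n(D)$ is $n$ times right adjunctible (Theorem \ref{thm:functors}).
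\end{itemize}
\end{mainthm}

In particular every $\bE_k$-monoidal $(\infty,m)$-category with duals and adjoints is $(k+m)$-dualizable (Corollary \ref{cor:Ek}). No finiteness, semisimplicity or pivotal structure is required.

The endomorphisms of the $(n-1)$-fold identity of $P_n(C)$ form a $\V$-linear monoidal category, the {\it centre} of $C$. We call $C$ {\it smooth} if the unit of its centre is atomic (Definition \ref{def:smooth}). For $n=1$ this is the usual smoothness of an enriched category.

\begin{mainthm}[Theorem \ref{thm:full}]\label{thmB}
Let $C$ be a $\V$-$n$-category with adjoints. Then $P_n(C)$ is $(n+1)$-dualizable if and only if $C$ is smooth and $P_{n-1}(C(x,y))$ is $n$-dualizable for all objects $x,y$.
\end{mainthm}

\begin{mainthm}[Theorem \ref{thm:fusion}, Corollary \ref{cor:fusion}]\label{thmC}
Over an algebraically closed field of characteristic zero, every finite semisimple $n$-category is $(n+1)$-dualizable. In particular every multifusion $n$-category is $(n+2)$-dualizable.
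\end{mainthm}

We neither prove nor use the cobordism hypothesis. It is needed only to translate these theorems into the existence of field theories.

\subsection{Testing Adjoints on Representables}
The proofs never write down the dualizability data. Instead we show that each representable presheaf, regarded as a morphism $x_!\colon\one\to P_n(C)$, is $n$ times right adjunctible. By the Yoneda lemma its unit and counit are induced by the identity and composition functors of $C$. These are functors between $(n-1)$-categories with adjoints, so we can argue by induction. For monoidal categories this property of $x_!$ is Gaitsgory's formulation of rigidity \cite{Gai}.

The morphisms $x_!$ jointly generate $P_n(C)$. Our {\it descent theorem} (Theorem \ref{thm:descent}) says that adjunctibility can be tested after composing with such a generating family. It too is proved by induction, because the counits of a generating family form a generating family one categorical level higher. This recursion is modelled on the definition of a condensation in \cite{GJF}, but it requires no splitting.

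\subsection{Outline}
Section \ref{sec:review} reviews presentable $n$-categories, higher presheaves and adjunctibility. In Section \ref{sec:descent} we prove the descent theorem. Sections \ref{sec:main}, \ref{sec:full} and \ref{sec:fusion} contain the proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}, respectively. Section \ref{sec:examples} gives examples and a counter-example, and Section \ref{sec:next} lists some remaining problems.

\subsection{Background}
We use the higher algebra of \cite{HA}, enriched $\infty$-categories and their presheaves \cite{GH,Hin1,Hin2,Hei,RZ}, and the theorem of Riehl and Verity that a morphism with a right adjoint extends uniquely to a coherent adjunction \cite{RV}. Section \ref{sec:fusion} uses two further results, which are stated there.

\subsection{Notation}
From now on {\it category} means $(\infty,1)$-category and {\it $n$-category} means $(\infty,n)$-category. We write composition of morphisms, whiskering and horizontal composition by juxtaposition, so $gf$ means first $f$ and then $g$. We write $\circ$ for vertical composition. The right and left adjoints of $f$ are $f^R$ and $f^L$. Postcomposition and precomposition with $f$ are $f_*$ and $f^*$. Coproducts are written $\bigoplus$ and monoidal units $\one$.

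\section{Higher Presheaves and Higher Adjoints}\label{sec:review}
In this section we set up the ambient higher categories and collect the elementary properties of iterated adjoints.

\subsection{Presentable \texorpdfstring{$n$}{n}-Categories}
Fix an uncountable regular cardinal $\kappa$. Throughout, {\it compact} means $\kappa$-compact, and $\M^c\subseteq\M$ is the full subcategory of compact objects. Let $\PR$ be the category of $\kappa$-compactly generated presentable categories and left adjoint functors that preserve compact objects.

With Lurie's tensor product, $\PR$ is itself an object of $\CAlg(\PR)$, and so is $\Mod_\W(\PR)$ for every $\W\in\CAlg(\PR)$ \cite{Ste1,Aok}. The functor $\M\mapsto\M^c$ from $\Mod_\W(\PR)$ to categories preserves limits.

\begin{definition}
Fix $\V\in\CAlg(\PR)$. Let $\V_0=\V$ and $\V_{k+1}=\Mod_{\V_k}(\PR)$.
\end{definition}

Every $\M\in\V_{k+1}$ is enriched over $\V_k$, its colimits are colimits in the enriched sense, and $\V_k$-linear functors are enriched functors \cite{GH,Hei}. This applies in particular to $\V_k$, which is the unit of $\V_{k+1}$. We denote its mapping objects by $[X,Y]$.

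\begin{notation}\label{not:enriched}
Let $\K$ be a $\V_k$-enriched category with $k\geq1$. Then each $\K(X,Y)$ is a presentable category, which is in turn enriched over $\V_{k-1}$. A {\it morphism} $X\to Y$ is a map $\one\to\K(X,Y)$ in $\V_k$, which is the same as a compact object of $\K(X,Y)$. A {\it $2$-morphism} is a morphism of $\K(X,Y)$, and so on. In this way $\K$ has an underlying $(k+1)$-category. The symmetric monoidal $(n+1)$-category of the introduction is the one underlying $\V_n$.
\end{notation}

Two features of this situation will be used constantly. First, composition with any object of $\K(X,Y)$, compact or not, is an enriched functor that preserves colimits. Second, compact objects are closed under composition, $\kappa$-small coproducts and geometric realizations.

\subsection{Enriched Presheaves}
Let $\W\in\CAlg(\PR)$. We call a $\W$-category $A$ {\it $\kappa$-small} if its mapping objects are compact and it has fewer than $\kappa$ objects up to equivalence. Let $P(A)=\Fun(A^{\op},\W)$ be the category of enriched presheaves.

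\begin{proposition}\label{prop:presheaves}
The functor $P$ from $\W$-categories to $\Mod_\W(\PR)$ is symmetric monoidal and left adjoint to $\M\mapsto\M^c$. If $A$ is $\kappa$-small and $\Y\in\Mod_\W(\PR)$, then the following hold.
\begin{enumerate}
\item $P(A)$ is dualizable with dual $P(A^{\op})$. The evaluation and the coevaluation are both given by the bimodule $A(-,-)$.
\item The mapping object $[P(A),\Y]$ is the category $\Fun(A,\Y)$ of enriched functors. Its compact objects are the functors with compact values. If $O$ is a set of representatives of the objects of $A$, then the restriction to $\Y^O$ is monadic, with monad $(TH)_y=\bigoplus_{x\in O}A(x,y)\otimes H_x$.
\item The morphism $x_!\colon\W\to P(A)$ that picks out $A(-,x)$ has a right adjoint $x^*$ in $\Mod_\W(\PR)$, given by evaluation at $x$. The unit is $\id_x\colon\one\to A(x,x)$, and the counit is the map of bimodules
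\[A(-,x)\otimes A(x,-)\to A(-,-)\]
given by composition.
\end{enumerate}
\end{proposition}

\begin{proof}
Apart from the claims about compactness, these are the enriched Yoneda lemma and the standard properties of enriched presheaves \cite{Hin1,Hin2,Hei,RZ}.

The objects $w\otimes A(-,x)$ with $w$ compact are compact generators of $P(A)$, which gives the first sentence. The functors $A(x,-)\otimes y$ with $y$ compact are compact generators of $\Fun(A,\Y)$, and they have compact values. Conversely, a functor with compact values is the realization of its bar resolution, whose terms are compact. It follows that the evaluation, the coevaluation and $x^*$ preserve compact objects.
\end{proof}

\begin{definition}
A {\it $\V$-$0$-category} is an object of $\V$. It is {\it $\kappa$-small} if it is compact. A {\it $\V$-$n$-category} is a category enriched over $\V$-$(n-1)$-categories. It is {\it $\kappa$-small} if its mapping categories are $\kappa$-small and it has fewer than $\kappa$ objects up to equivalence.

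We define a symmetric monoidal functor $P_n$ from $\V$-$n$-categories to $\V_n$. Let $P_0$ be the identity. For $n\geq1$ let $P_n(C)=P(A)$, where $A$ is the $\V_{n-1}$-category with the objects of $C$ and
\[A(x,y)=P_{n-1}(C(x,y)).\]
\end{definition}

Dualizable objects of $\V_n$ are compact, because the unit is. So it follows by induction that $A$ is $\kappa$-small and $P_n(C)$ is dualizable whenever $C$ is $\kappa$-small. {\it From now on all $\V$-$n$-categories are assumed to be $\kappa$-small.} Any given small one satisfies this for large $\kappa$.

\begin{remark}\label{rem:Un}
By induction, $P_n$ has a right adjoint $U_n$, which takes $\Y$ to $\Y^c$ with the mapping categories $U_{n-1}\Y(x,y)$. So a morphism $M\colon P_n(C)\to\Y$ is a functor $C\to U_n\Y$. For $n\geq2$ it therefore induces a functor of underlying $2$-categories, and so it preserves adjunctions.
\end{remark}

\begin{definition}
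For $n\leq1$ every $\V$-$n$-category {\it has adjoints}. For $n\geq2$ a $\V$-$n$-category {\it has adjoints} if its mapping categories have adjoints and every morphism of its underlying $2$-category has a left and a right adjoint.
\end{definition}

\begin{lemma}\label{lem:tensoradj}
The unit $\V$-$n$-category has adjoints. If $C$ and $D$ have adjoints, then so do $C^{\op}$ and $C\otimes D$.
\end{lemma}

\begin{proof}
Only the last claim needs an argument. For $n\geq2$ every object of $C(x,x')\otimes D(y,y')$ is a pair of objects. So every morphism of $C\otimes D$ comes from the product of the underlying $2$-categories, where it has both adjoints. The mapping categories are handled by induction.
\end{proof}

\subsection{Adjunctible Morphisms}
In this subsection $\K$ is a $\V_k$-enriched category.

\begin{definition}
Every morphism of $\K$ is {\it $0$-right} and {\it $0$-adjunctible}. Let $1\leq m\leq k$.
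\begin{itemize}
\item A morphism is {\it $m$-right} if it has a right adjoint and the unit and counit are $(m-1)$-right.
\item A morphism $f$ is {\it $m$-adjunctible} if it is part of a doubly infinite chain of adjunctions $\cdots\dashv f^L\dashv f\dashv f^R\dashv\cdots$ in which all units and counits are $(m-1)$-adjunctible.
\end{itemize}
Here units and counits are regarded as morphisms of the $\V_{k-1}$-enriched categories $\K(X,X)$.
\end{definition}

The term $m$-right abbreviates {\it $m$ times right adjunctible} \cite{JFS}. Every $m$-adjunctible morphism is $m$-right. The $m$-adjunctible morphisms of $\K$ and of $\K^{\op}$ are the same, and for $m\geq1$ they are closed under taking adjoints.

\begin{lemma}\label{lem:basic}
Both classes contain the equivalences, are closed under composition, and are preserved by enriched functors and hence by whiskering. If $\M=\lim\M_i$ is a limit in $\V_{k+1}$, then a morphism between compact objects of $\M$ is $m$-right if and only if its image in every $\M_i$ is.
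\end{lemma}

\begin{proof}
We use induction on $m$. Enriched functors preserve adjunctions and induce enriched functors on mapping objects. The unit and counit of a composite adjunction are composites of whiskered units and counits. This gives the first sentence.

For the second, $\M^c$ is the limit of the enriched categories $\M_i^c$. Coherent adjunctions are unique \cite{RV}, so a morphism in a limit of $2$-categories has a right adjoint as soon as its images do. Its unit and counit lie in mapping objects that are again limits, so the induction applies.
\end{proof}

\begin{definition}
Let $m\leq n+1$. A compact object $X$ of $\V_n$ is {\it $m$-dualizable} if it is $m$-adjunctible as an endomorphism of the unit of $\V_{n+1}$.
\end{definition}

For $m\geq1$ this says that $X$ has a dual and that the evaluation and coevaluation are $(m-1)$-adjunctible, which is the usual notion \cite[Section 2.3]{LurTFT}.

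The next two lemmas are versions of known results, see \cite[Section 3.4]{LurTFT} and \cite{Ara,SS}. We include proofs in the form we need.

\begin{lemma}\label{lem:ambi}
Let $m\geq1$ and let $f$ be $(m+1)$-right, with unit $\eta$ and counit $\eps$. Then $\eps^R$ and $\eta^R$ are the unit and counit of an adjunction $f^R\dashv f$, and $f$ is $m$-adjunctible.
\end{lemma}

\begin{proof}
Taking right adjoints in the triangle identities for $f\dashv f^R$ gives the triangle identities for $f^R\dashv f$. So $f$ lies in a periodic chain of adjunctions. By induction $\eta$ and $\eps$ are $(m-1)$-adjunctible, and hence so are $\eta^R$ and $\eps^R$.
\end{proof}

\begin{lemma}\label{lem:parity}
Let $0\leq m<k$.
\begin{enumerate}
\item If $f$ is part of a doubly infinite chain of adjunctions whose units and counits are $m$-right, then $f$ is $(m+1)$-adjunctible.
\item An $m$-right $2$-morphism between $(m+1)$-right morphisms is $m$-adjunctible.
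\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are trivial for $m=0$. We let $m\geq1$ and use induction. Call a $2$-morphism {\it $m$-left} if it has a left adjoint and the unit and counit are $(m-1)$-right.

Let $f,g\colon X\to Y$ be $(m+1)$-right, let $\alpha\colon f\to g$, and let $\bar\alpha\colon g^R\to f^R$ be its mate. Each of $\alpha$ and $\bar\alpha$ is obtained from the other by whiskering and composing with whiskered units and counits. So $\alpha$ is $m$-right if and only if $\bar\alpha$ is.

On the other hand, $f^R$ represents the enriched presheaf $t\mapsto\K(Y,Y)(ft,\id_Y)$. By the Yoneda lemma, $f\mapsto f^R$ is thus a contravariant enriched functor on the morphisms that have a right adjoint. It takes $\alpha$ to $\bar\alpha$, and it is fully faithful because
\[\K(Y,X)(g^R,f^R)\simeq\K(Y,Y)(fg^R,\id_Y)\simeq\K(X,Y)(f,g).\]
So $\bar\alpha$ is $m$-right if and only if $\alpha$ is $m$-left.

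Hence a $2$-morphism between $(m+1)$-right morphisms is $m$-right if and only if it is $m$-left. The right adjoint of an $m$-right $2$-morphism is $m$-left, and the left adjoint of an $m$-left one is $m$-right. So an $m$-right $\alpha$ lies in a doubly infinite chain with $(m-1)$-right units and counits. By (1) for $m-1$ it is $m$-adjunctible, which proves (2).

In (1), the members of the chain and their composites are $(m+1)$-right. So (2) applies to all the units and counits.
\end{proof}

Applying this to endomorphisms of the unit of $\V_{n+1}$, where left and right duals agree, gives the following result.

\begin{corollary}\label{cor:parity}
Let $0\leq m\leq n$. A dualizable object of $\V_n$ is $(m+1)$-dualizable if and only if its evaluation and coevaluation are $m$-right. An $m$-right morphism between $(m+1)$-dualizable objects is $m$-adjunctible.
\end{corollary}

\section{Descent for Adjoints}\label{sec:descent}
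In this section we show that adjunctibility can be tested on a sufficiently adjunctible cover. Throughout, $\K$ is a $\V_k$-enriched category with $k\geq1$.

\subsection{Introducing Covers}

\begin{definition}
A morphism $\pi\colon Y\to X$ is a {\it cover} if it has a right adjoint and the functor $\pi^*\colon\K(X,Z)^c\to\K(Y,Z)^c$ is conservative for every $Z$.
\end{definition}

\begin{notation}\label{not:cover}
We always write $\sigma$ for the right adjoint of $\pi$, and $\eps\colon S=\pi\sigma\to\id_X$ for the counit. If $\pi$ is $2$-right we write $\nu=\eps^R\colon\id_X\to S$. By Lemma \ref{lem:ambi}, $\nu$ is the unit of an adjunction $\sigma\dashv\pi$. For a family $\pi_i$ we use the same letters with the index $i$.
\end{notation}

\begin{lemma}\label{lem:cover}
For an adjunction $\pi\dashv\sigma$ the following are equivalent.
\begin{enumerate}
\item $\pi$ is a cover.
\item $\sigma_*\colon\K(Z,X)^c\to\K(Z,Y)^c$ is conservative for every $Z$.
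\item The bar construction of the comonad $S$ gives an equivalence $|S^{\bullet+1}|\to\id_X$.
\end{enumerate}
In this case $\pi^*$ and $\sigma_*$ are conservative on all objects, compact or not.
\end{lemma}

\begin{proof}
The augmented bar construction becomes split after applying $\pi^*$ or $\sigma_*$, and both functors preserve realizations. So each of (1) and (2) implies (3).

If (3) holds, then $u\simeq|uS^{\bullet+1}|$ naturally in $u\in\K(X,Z)$, and each term is a functor of $u\pi$. So $\pi^*$ is conservative. The argument for $\sigma_*$ is the same.
\end{proof}

\begin{remark}\label{rem:dual}
Let $\pi$ be an $m$-right cover in $\K$. In $\K^{\op}$ the morphism $\sigma$ has the right adjoint $\pi$, with the same unit and counit. So by Lemma \ref{lem:cover}, $\sigma$ is an $m$-right cover in $\K^{\op}$. Every statement about covers therefore has a dual.
\end{remark}

The following observation drives all our inductions.

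\begin{lemma}\label{lem:counitcover}
Let $\pi\colon Y\to X$ be an $m$-right cover with $m\geq2$. For all objects $u\in\K(X,Z')$ and $v\in\K(Z,X)$, the morphism $u\eps v\colon uSv\to uv$ is an $(m-1)$-right cover in $\cH=\K(Z,Z')$.
\end{lemma}

\begin{proof}
It is $(m-1)$-right by Lemma \ref{lem:basic}. By Lemma \ref{lem:cover} we have $uv\simeq|uS^{\bullet+1}v|$, and hence
\[\cH(uv,t)^c\simeq\Tot\,\cH(uS^{\bullet+1}v,t)^c\]
for every $t$. The projection from a totalization of categories to its zeroth term is conservative.
\end{proof}

If $\pi$ is $2$-right, then the adjunction $\sigma\dashv\pi$ also makes $S$ a monad. So the powers of $S$ form an augmented cosimplicial object as well.

\begin{lemma}\label{lem:cobar}
Let $\pi$ be a $2$-right cover and let $u,v$ be as in Lemma \ref{lem:counitcover}. Then $uv\to\Tot(uS^{\bullet+1}v)$ is an equivalence.
\end{lemma}

\begin{proof}
Fix $t\in\cH$. It suffices to show that the augmented cosimplicial category $\mathcal{C}^j=\cH(t,uS^{j+1}v)^c$, $j\geq-1$, is a limit diagram. By \cite[Corollary 4.7.5.3]{HA} this holds under the following two conditions.
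\begin{enumerate}
\item $\mathcal{C}^{-1}$ has realizations, and $\mathcal{C}^{-1}\to\mathcal{C}^0$ preserves them and is conservative.
\item For every $\alpha\colon[j]\to[j']$, the square formed by $d^0\colon\mathcal{C}^j\to\mathcal{C}^{j+1}$, by $d^0\colon\mathcal{C}^{j'}\to\mathcal{C}^{j'+1}$ and by the maps induced by $\alpha$ is left adjointable.
\end{enumerate}
The functor in (1) is postcomposition with $u\nu v$, the right adjoint of the cover $u\eps v$. So (1) follows from Lemma \ref{lem:cover}.

In (2), $d^0$ is induced by $\nu$ in the first factor of $SS^{j+1}$, and $\alpha$ acts on the remaining factors. So the square comes from a naturality square, at $\nu$, of an enriched natural transformation $(-)S^{j+1}\to(-)S^{j'+1}$. Since $\nu$ has the left adjoint $\eps$, it is left adjointable.
\end{proof}

\subsection{Existence of Adjoints}
We recall a standard criterion. Let $g\colon V\to W$ be a morphism. For each $Z$ the functor $g_*\colon\K(Z,V)\to\K(Z,W)$ preserves colimits, so it has a right adjoint $G_Z$. Let $r=G_W(\id_W)$. The counit $gr\to\id_W$ induces {\it comparison maps}
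\[\beta_w\colon rw\to G_Z(w),\qquad w\in\K(Z,W),\]
natural in $w$. Then $g$ has a right adjoint if and only if $r$ is compact and all $\beta_w$ are equivalences, and in that case $g^R=r$.

\begin{lemma}\label{lem:R}
Let $\pi\colon Y\to X$ be a cover and let $g\colon X\to W$. If $g\pi$ has a right adjoint, then so does $g$.
\end{lemma}

\begin{proof}
The right adjoint of $(g\pi)_*$ is $\sigma_*G_Z$, and the comparison maps of $g\pi$ are the maps $\sigma\beta_w$. So these are equivalences, and $\sigma r$ is compact. As $\sigma_*$ is conservative, the $\beta_w$ are equivalences. Finally $r\simeq|S^{\bullet}\pi\sigma r|$ is a realization of compact objects.
\end{proof}

For adjoints on the other side we need one more degree of adjunctibility. The next lemma extends the fact that a module over a rigid monoidal category is dualizable if its underlying category is \cite{Gai}.

\begin{lemma}\label{lem:L}
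Let $\pi\colon Y\to X$ be a $2$-right cover and let $g\colon W\to X$. If $\sigma g$ has a right adjoint $h$, then $g$ has a right adjoint.
\end{lemma}

\begin{proof}
Here $G_Z\colon\K(Z,X)\to\K(Z,W)$ and $r=G_X(\id_X)$. We first show that $\beta_{\pi y}$ is an equivalence for every $y\in\K(Z,Y)$. It factors as
\[r\pi y\xrightarrow{\ \beta_\pi y\ }G_Y(\pi)y\longrightarrow G_Z(\pi y).\]
Since $\pi\dashv\sigma$, the functor $\pi^*$ has the left adjoint $\sigma^*$, which commutes with $g_*$. Passing to right adjoints shows that $\beta_\pi$ is an equivalence. Since $\sigma\dashv\pi$, the functor $G_Z\pi_*$ is right adjoint to $(\sigma g)_*$. So $G_Y(\pi)\simeq h$, and the second map is a comparison map of $\sigma g$, hence an equivalence.

Now let $x\in\K(Z,X)$ be arbitrary. The functor $G_Z$ preserves limits. So Lemma \ref{lem:cobar}, applied with $u=r$ and with $u=\id_X$, identifies $\beta_x$ with the totalization of the maps
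\[rS^{j+1}x\to G_Z(S^{j+1}x),\qquad j\geq0.\]
These are equivalences by the first paragraph. Finally $r\simeq|r\pi\sigma S^{\bullet}|\simeq|h\sigma S^\bullet|$ is compact.
\end{proof}

\subsection{The Descent Theorem}

\begin{theorem}\label{thm:descent}
Let $1\leq m\leq k$ and let $\pi\colon Y\to X$ be an $m$-right cover.
\begin{enumerate}
\item A morphism $g\colon X\to W$ is $m$-right if and only if $g\pi$ is.
\item A morphism $g\colon X\to W$ is $(m-1)$-adjunctible if and only if $g\pi$ is.
\item A morphism $g\colon W\to X$ is $(m-1)$-adjunctible if and only if $\sigma g$ is.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are necessary by Lemmas \ref{lem:basic} and \ref{lem:ambi}. We prove sufficiency by induction on $m$, for all $k$ and $\K$ at once. For $m=1$, (1) is Lemma \ref{lem:R} and the other claims are empty.

Let $m\geq2$. By Lemma \ref{lem:counitcover} the induction hypothesis applies to every whiskering of $\eps$. By Lemma \ref{lem:ambi}, $\eps$ and $\nu$ are $(m-2)$-adjunctible.

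We record two pairs of formulas for a morphism $g\colon X\to W$. Suppose that $g\dashv g^R$, with unit $\eta_g$ and counit $\eps_g$. Then $g\pi\dashv\sigma g^R$, and the unit and counit of this adjunction satisfy
\begin{equation}\label{eq:right}
\eps_g\circ(g\eps g^R)\simeq\eps_{g\pi},\qquad
\eta_g\circ\eps\simeq(\eps\,g^Rg\,\eps)\circ(\pi\eta_{g\pi}\sigma).
\end{equation}
The first formula is the definition of $\eps_{g\pi}$. The second follows from $\eta_{g\pi}=(\sigma\eta_g\pi)\circ\eta_\pi$, interchange and a triangle identity. Similarly, suppose that $g^L\dashv g$, with unit $\eta'_g$ and counit $\eps'_g$. Composing with $\sigma\dashv\pi$ gives $\sigma g^L\dashv g\pi$, and
\begin{equation}\label{eq:left}
(g\nu g^L)\circ\eta'_g\simeq\eta'_{g\pi},\qquad
\nu\circ\eps'_g\simeq(\pi\eps'_{g\pi}\sigma)\circ(\nu\,g^Lg\,\nu).
\end{equation}

To prove (1), let $g\pi$ be $m$-right. Then $g^R$ exists by Lemma \ref{lem:R}, and the right hand sides in \eqref{eq:right} are $(m-1)$-right. By (1) for the covers $g\eps g^R$ and $\eps$, both $\eps_g$ and $\eta_g$ are $(m-1)$-right.

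To prove (2) and (3), let $\mathcal{A}$ be the class of morphisms $g$ out of $X$ such that $g\pi$ is $(m-1)$-adjunctible. Let $\mathcal{B}$ be the class of morphisms $g$ into $X$ such that $\sigma g$ is $(m-1)$-adjunctible.

A morphism $g\in\mathcal{A}$ has a right adjoint by Lemma \ref{lem:R}, and a left adjoint by the dual of Lemma \ref{lem:L}. Both lie in $\mathcal{B}$, because $\sigma g^R\simeq(g\pi)^R$ and $\sigma g^L\simeq(g\pi)^L$. Dually, a morphism in $\mathcal{B}$ has both adjoints, and they lie in $\mathcal{A}$. So every member of either class is part of a doubly infinite chain, in which each adjunction has the form $g\dashv g^R$ or $g^L\dashv g$ with $g\in\mathcal{A}$.

For $g\in\mathcal{A}$, the right hand sides in \eqref{eq:right} and \eqref{eq:left} are $(m-2)$-adjunctible. By (2) for the covers $g\eps g^R$ and $\eps$, so are $\eps_g$ and $\eta_g$. By (3) for the covers $g\eps g^L$ and $\eps$, whose right adjoints are $g\nu g^L$ and $\nu$, so are $\eta'_g$ and $\eps'_g$.
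\end{proof}

\subsection{Covering Families}
We also need the theorem for families. In this subsection we assume that $\K\in\V_{k+1}$, so that $\K$ has coproducts. The mapping objects of $\K$ are then of the same kind. All families have fewer than $\kappa$ members.

\begin{lemma}\label{lem:sums}
Let $0\leq m\leq k$ and let $f_i\colon Y_i\to X$ be $m$-right. Then the induced morphism $f\colon Y=\bigoplus Y_i\to X$ is $m$-right. If $m\geq1$, then $Y$ is also the product of the $Y_i$, the components of $f^R$ are the $f_i^R$, and the counit is the map $\bigoplus f_if_i^R\to\id_X$ given by the counits of the $f_i$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $\iota_i\colon Y_i\to Y$ be the inclusions. Define $p_i\colon Y\to Y_i$ by requiring that $p_i\iota_l$ is the identity for $l=i$, and the initial object $0$ otherwise. Then $\id_Y\simeq\bigoplus\iota_ip_i$. As composition preserves coproducts, the $p_i$ exhibit $Y$ as a product, and morphisms between coproducts compose as matrices.

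This gives the stated adjunction. Its counit is $(m-1)$-right by induction. Its unit lies in $\K(Y,Y)\simeq\prod_{i,l}\K(Y_l,Y_i)$. The diagonal entries are the units of the $f_i$. The other entries are the maps $0\to f_i^Rf_l$, which are $(m-1)$-right by induction, applied to the empty family. So the unit is $(m-1)$-right by Lemma \ref{lem:basic}.
\end{proof}

\begin{definition}
Let $m\geq1$. An {\it $m$-right covering family} of $X$ is a family of $m$-right morphisms $\pi_i\colon Y_i\to X$ such that the functors $\pi_i^*$ are jointly conservative on $\K(X,Z)^c$ for every $Z$.
\end{definition}

By Lemma \ref{lem:sums} the induced morphism $\pi\colon\bigoplus Y_i\to X$ is then an $m$-right cover. Composing with an $m$-right covering family of each $Y_i$ gives another $m$-right covering family of $X$.

\begin{corollary}\label{cor:families}
Let $\pi_i\colon Y_i\to X$ be an $m$-right covering family.
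\begin{enumerate}
\item A morphism $g\colon X\to W$ is $m$-right if and only if all $g\pi_i$ are.
\item A morphism $g\colon X\to W$ is $(m-1)$-adjunctible if and only if all $g\pi_i$ are.
\item A morphism $g\colon W\to X$ is $(m-1)$-adjunctible if and only if all $\sigma_ig$ are.
\item If $m\geq2$, then the morphisms $u\eps_iv$ form an $(m-1)$-right covering family of $uv$, for all $u\in\K(X,Z')$ and $v\in\K(Z,X)$.
\item If $m\geq2$, then a morphism $\phi\colon u\to v$ of $\K(X,X)$ is $(m-1)$-right if and only if all $\sigma_i\phi\pi_l$ are.
\end{enumerate}
\end{corollary}

\begin{proof}
All the conditions are clearly necessary. Claim (1) follows from Theorem \ref{thm:descent} and Lemma \ref{lem:sums}, and (4) follows from Lemmas \ref{lem:counitcover} and \ref{lem:sums}.

For (2) and (3) we may assume $m\geq2$. The codiagonal $\nabla\colon\bigoplus_iW\to W$ is $m$-right, so $\nabla$ and $\nabla^R$ are $(m-1)$-adjunctible. Coproducts of $(m-1)$-adjunctible morphisms are $(m-1)$-adjunctible, since $\bigoplus$ is an enriched functor. Now apply Theorem \ref{thm:descent}, using $g\pi\simeq\nabla(\bigoplus g\pi_i)$ in (2) and $\sigma g\simeq(\bigoplus\sigma_ig)\nabla^R$ in (3).

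For (5), applying (4) twice shows that the morphisms $\eps_iu\eps_l\colon S_iuS_l\to u$ form an $(m-1)$-right covering family. By interchange
\[\phi\circ(\eps_iu\eps_l)\simeq(\eps_iv\eps_l)\circ\big(\pi_i(\sigma_i\phi\pi_l)\sigma_l\big),\]
and so the claim follows from (1).
\end{proof}

\section{Dualizability of \texorpdfstring{$n$}{n}-Categories with Adjoints}\label{sec:main}
In this section we prove Theorem \ref{thmA}. We first show that the representable presheaves form an $n$-right covering family, and then apply descent.

\subsection{Adjoints of Natural Transformations}
The adjoints in $C$ enter only through the following lemma. Its first step is the familiar observation that lax module functors over a rigid monoidal category are strong \cite{Gai,DSPS}.

\begin{lemma}\label{lem:pointwise}
Let $C$ be a $\V$-$n$-category with adjoints, let $\Y\in\V_n$ and let $0\leq m\leq n-1$. Let $f\colon M\to N$ be a morphism between compact objects of $\F=[P_n(C),\Y]$. If every component $f_x\colon Mx\to Nx$ is $m$-right in $\Y$, then $f$ is $m$-right in $\F$.
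\end{lemma}

\begin{proof}
We may assume $m\geq1$, so that $n\geq2$. Let $O$ and $T$ be as in Proposition \ref{prop:presheaves}. For $H,H'\in\F$ the bar resolution of $H$ gives an equivalence
\begin{equation}\label{eq:end}
\F(H,H')\simeq\Tot\,\Y^O(T^\bullet H,H')
\end{equation}
in $\V_{n-1}$, natural in $H'$. Let $r=(f_x^R)_x$ be the right adjoint of $f$ in $\Y^O$.

{\it Step 1.} Let $a_M\colon TM\to M$ and $a_N\colon TN\to N$ be the actions. We claim that the mate $a_M\,T(r)\to r\,a_N$ of the equivalence $f\,a_M\simeq a_N\,T(f)$ is invertible.

Its components are morphisms of the categories $[P_{n-1}(C(x,y)),\Y(Nx,My)]$. So we can test invertibility at each object $a$ of $C(x,y)$. There it is the mate
\[M(a)f_x^R\to f_y^RN(a)\]
of the naturality equivalence for $a$. Let $b$ be a left adjoint of $a$. By Remark \ref{rem:Un}, $M(b)\dashv M(a)$ and $N(b)\dashv N(a)$. The displayed map is obtained from the naturality equivalence $N(b)f_y\simeq f_xM(b)$ by passing to right adjoints. So it is invertible.

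{\it Step 2.} We show that $f$ has a right adjoint in $\F$. Let $H$ be compact, and pass to compact objects in \eqref{eq:end}. The totalization can be computed using only the coface maps.

On each term, $f_*$ has the right adjoint $r_*$. All cofaces but one are precompositions in $\Y^O$, and so they commute with $r_*$. The remaining one is $\psi\mapsto a_{H'}\,T(\psi)$, and it commutes with $r_*$ by Step 1. By \cite[Corollary 4.7.4.18]{HA}, the functor $f_*\colon\F(H,M)^c\to\F(H,N)^c$ has a right adjoint $G_H$, which is given by $r_*$ after restriction to $\Y^O$.

The comparison maps $G_N(\id_N)w\to G_H(w)$ therefore become equivalences in $\Y^O$, and so they are equivalences by \eqref{eq:end}. Hence $G_N(\id_N)$ is a right adjoint of $f$.

{\it Step 3.} The unit of $f$ is a morphism of $\F(M,M)$. Its image in the zeroth term of \eqref{eq:end} is the family of units of the $f_x$, which is $(m-1)$-right. The projection to any other term factors through the zeroth one by an enriched functor. So the unit is $(m-1)$-right by Lemma \ref{lem:basic}. The same argument applies to the counit.
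\end{proof}

\subsection{Functors, Bimodules and Objects}

\begin{theorem}\label{thm:functors}
Let $n\geq1$ and let $C$ and $D$ be $\V$-$n$-categories with adjoints.
\begin{enumerate}
\item The morphisms $x_!\colon\one\to P_n(C)$, for $x$ in a set of representatives of the objects of $C$, form an $n$-right covering family in $\V_n$.
\item For every functor $F\colon C\to D$, the morphism $P_n(F)$ is $n$-right.
\end{enumerate}
\end{theorem}

\begin{proof}
Claim (2) holds trivially for $n=0$. We assume it for $n-1$ and prove both claims for $n$.

By Proposition \ref{prop:presheaves}, $x_!$ has a right adjoint. The unit is $P_{n-1}$ of the functor $\id_x\colon\one\to C(x,x)$. The counit is a morphism between compact objects of
\[[P_n(C),P_n(C)]\simeq[P_n(C^{\op}\otimes C),\V_{n-1}],\]
and its component at $(y,z)$ is $P_{n-1}$ of the composition functor
\[C(y,x)\otimes C(x,z)\to C(y,z).\]
These are functors between $\V$-$(n-1)$-categories with adjoints by Lemma \ref{lem:tensoradj}. So by induction the unit and the components of the counit are $(n-1)$-right. By Lemma \ref{lem:pointwise}, applied to $C^{\op}\otimes C$, the counit itself is $(n-1)$-right. Hence $x_!$ is $n$-right.

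The family is covering because equivalences between enriched functors are detected on objects. This proves (1). Finally $P_n(F)x_!\simeq(Fx)_!$ is $n$-right by (1) for $D$, and so (2) follows from Corollary \ref{cor:families}(1).
\end{proof}

A morphism $M\colon P_n(C)\to P_n(D)$ is a bimodule, whose values are the objects $M(x,y)=y^*Mx_!$ of $\V_{n-1}$.

\begin{theorem}\label{thm:bimodules}
Let $n\geq1$ and let $C$ and $D$ be $\V$-$n$-categories with adjoints. A morphism $M\colon P_n(C)\to P_n(D)$ is $(n-1)$-adjunctible if and only if all $M(x,y)$ are $(n-1)$-dualizable.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:functors} and parts (2) and (3) of Corollary \ref{cor:families}, $M$ is $(n-1)$-adjunctible if and only if all the morphisms $y^*Mx_!\colon\one\to\one$ are. This is the definition of their $(n-1)$-dualizability.
\end{proof}

\begin{theorem}\label{thm:objects}
Let $C$ be a $\V$-$n$-category with adjoints. Then $P_n(C)$ is $n$-dualizable.
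\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=0$ being empty. By Proposition \ref{prop:presheaves}, $P_n(C)$ has the dual $P_n(C^{\op})$. The values of
\[\ev\colon P_n(C^{\op}\otimes C)\to\one\qquad\text{and}\qquad\coev\colon\one\to P_n(C\otimes C^{\op})\]
are the objects $P_{n-1}(C(x,y))$, which are $(n-1)$-dualizable by induction. So $\ev$ and $\coev$ are $(n-1)$-adjunctible by Theorem \ref{thm:bimodules}.
\end{proof}

\section{From \texorpdfstring{$n$}{n}-Dualizability to Full Dualizability}\label{sec:full}
In this section we prove Theorem \ref{thmB}. The evaluation can be handled by descent. For the coevaluation we show that, at each level, the counit is automatically adjunctible, so that only the iterated unit remains.

\subsection{The Centre}
Let $C$ be a $\V$-$n$-category with $n\geq1$. We define objects $\Z_j\in\V_j$ with compact objects $g_j\in\Z_j$, for $j=n,\dots,1$, by
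\[\Z_n=[P_n(C),P_n(C)],\quad g_n=\id,\qquad\Z_{j-1}=\Z_j(g_j,g_j),\quad g_{j-1}=\id_{g_j}.\]
We regard $g_j$ as a morphism $\one\to\Z_j$ of $\V_j$. Then $g_n$ is the coevaluation of $P_n(C)$. If $j\geq2$ and $g_j$ has a right adjoint, then this adjoint is $\Z_j(g_j,-)$. So $g_j^Rg_j\simeq\Z_{j-1}$, and the unit of the adjunction is $g_{j-1}$.

\begin{definition}\label{def:smooth}
The {\it centre} of $C$ is $\Z_1$, and its {\it unit} is $g_1$. We call $C$ {\it smooth} if $g_1$ is {\it atomic}, meaning that it has a right adjoint in $\V_1$. Equivalently, the functor $\Z_1(g_1,-)\colon\Z_1\to\V$ preserves colimits, $\V$-tensors and compact objects.
\end{definition}

For $n=1$ the centre is the category of $C$-bimodules, with the diagonal bimodule as unit. If $C$ is the delooping of a monoidal category, it is the Drinfeld centre of the category of presheaves.

\subsection{Atlases}

\begin{definition}
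Let $j\geq1$ and let $g\colon\one\to Z$ be a morphism of $\V_j$. An {\it atlas} for $g$ is a $j$-right covering family $\pi_i\colon Y_i\to Z$ such that all the morphisms $\sigma_i\pi_l$ and $h_i=\sigma_ig$ are $j$-adjunctible. We call the $h_i$ the {\it components} of $g$.
\end{definition}

\begin{lemma}\label{lem:atlas}
Let $j\geq2$ and let $(\pi_i)$ be an atlas for $g$. Then $g$ has a right adjoint, and the counit $\eps_g$ is $(j-1)$-right. Moreover, the morphisms
\[\pi_i'=g^R\eps_ig\colon h_i^Rh_i\to g^Rg\]
of $\V_{j-1}$ form an atlas for the unit $\eta_g\colon\one\to g^Rg$, whose components are the units of the $h_i$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:families}(3), $g$ is $(j-1)$-adjunctible, so it has a right adjoint. Composing with $\sigma_i\dashv\pi_i$ gives $h_i^R\simeq g^R\pi_i$, with unit $\eta_{h_i}=(g^R\nu_ig)\circ\eta_g$. Consider the $2$-morphisms
\begin{equation}\label{eq:actions}
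\sigma_i\eps_lg\colon(\sigma_i\pi_l)h_l\to h_i,\qquad
g^R\eps_i\pi_l\colon h_i^R(\sigma_i\pi_l)\to h_l^R.
\end{equation}
They are $(j-1)$-right, and their sources and targets are $j$-adjunctible. By Lemma \ref{lem:parity} they are $(j-1)$-adjunctible. Hence so are their right adjoints $\sigma_i\nu_lg$ and $g^R\nu_i\pi_l$.

By interchange and a triangle identity for $\sigma_l\dashv\pi_l$ we have
\[\sigma_i\eps_g\pi_l\simeq\big((\sigma_i\pi_l)\,\eps_{h_l}\big)\circ\big((\sigma_i\nu_lg)\,h_l^R\big),\]
where $\eps_{h_l}$ is the counit of $h_l$. Both factors are $(j-1)$-adjunctible. So $\eps_g$ is $(j-1)$-right by Corollary \ref{cor:families}(5).

By Corollary \ref{cor:families}(4) the $\pi'_i$ form a $(j-1)$-right covering family, with right adjoints $\sigma_i'=g^R\nu_ig$. The components $\sigma'_i\circ\eta_g=\eta_{h_i}$ are $(j-1)$-adjunctible. Finally, the interchange law $\nu_i\circ\eps_l\simeq(S_i\eps_l)\circ(\nu_iS_l)$ gives
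\[\sigma_i'\circ\pi_l'\simeq\big(h_i^R(\sigma_i\eps_lg)\big)\circ\big((g^R\nu_i\pi_l)h_l\big),\]
which is $(j-1)$-adjunctible by what we showed about \eqref{eq:actions}.
\end{proof}

\subsection{The Criterion}

\begin{theorem}\label{thm:full}
Let $n\geq1$ and let $C$ be a $\V$-$n$-category with adjoints. The following are equivalent.
\begin{enumerate}
\item $P_n(C)$ is $(n+1)$-dualizable.
\item $C$ is smooth, and $P_{n-1}(C(x,y))$ is $n$-dualizable for all objects $x,y$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary \ref{cor:parity}, (1) holds if and only if $\ev$ and $\coev=g_n$ are $n$-right.

By Theorem \ref{thm:functors} and Corollary \ref{cor:families}(1), $\ev$ is $n$-right if and only if every $P_{n-1}(C(x,y))$ is $n$-right as an endomorphism of $\one$. By Corollary \ref{cor:parity} this means that every $P_{n-1}(C(x,y))$ is $n$-dualizable. We assume this from now on. It remains to show that $g_n$ is $n$-right if and only if $C$ is smooth.

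The representables form an $n$-right covering family of $\Z_n\simeq P_n(C\otimes C^{\op})$. By the Yoneda lemma, each $\sigma_ig_n$ has the form $P_{n-1}(C(x,y))$, and each $\sigma_i\pi_l$ is a tensor product of two such objects. So this family is an atlas for $g_n$.

Applying Lemma \ref{lem:atlas} repeatedly, we see that every $g_j$ has an atlas, and that for $j\geq2$ the morphism $g_j$ is $j$-right if and only if $g_{j-1}$ is $(j-1)$-right. So $g_n$ is $n$-right if and only if $g_1$ has a right adjoint.
\end{proof}

By induction we can remove all mention of higher dualizability from the criterion.

\begin{corollary}\label{cor:full}
Let $C$ be a $\V$-$n$-category with adjoints. Then $P_n(C)$ is $(n+1)$-dualizable if and only if the objects of $n$-morphisms of $C$ are dualizable in $\V$, and $C$ and all its iterated mapping categories of positive dimension are smooth.
\end{corollary}

\begin{example}\label{ex:sets}
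Let $\V$ be the category of vector spaces over a field. Regard a set $O$ as a discrete $\V$-$n$-category, so that $P_n(O)=\bigoplus_O\one$. Then $g_1$ corepresents a product indexed by $O$, so $O$ is smooth if and only if it is finite. Its iterated mapping categories are discrete with at most one object. Hence $\bigoplus_O\one$ is $(n+1)$-dualizable if and only if $O$ is finite. In particular, the number $n$ in Theorem \ref{thm:objects} is optimal.
\end{example}

\section{Finite Semisimple \texorpdfstring{$n$}{n}-Categories}\label{sec:fusion}
In this section we prove Theorem \ref{thmC}. Let $\kk$ be an algebraically closed field of characteristic zero, and let $\V=\Vect$ be the ordinary category of $\kk$-vector spaces. The objects of $\V_1$ are then ordinary $\kk$-linear presentable categories.

\subsection{Definitions and Two Known Results}

\begin{definition}\label{def:fss}
A $\Vect$-$1$-category $C$ is {\it finite semisimple} if $P_1(C)\simeq\Vect^r$ for some finite $r$. For $n\geq2$, a $\Vect$-$n$-category $C$ is {\it finite semisimple} if the following conditions hold.
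\begin{itemize}
\item {\bf Adjoints:} $C$ has adjoints.
\item {\bf Local Semisimplicity:} All mapping categories of $C$ are finite semisimple.
\item {\bf Finiteness:} There is a finite set $O$ of objects such that the restriction functor $P_n(C)\to\V_{n-1}^O$ is conservative.
\end{itemize}
A {\it multifusion $n$-category} is a monoidal finite semisimple $n$-category in which every object has a left and a right dual.
\end{definition}

The finiteness condition holds, for example, if every object is a finite direct sum of objects in $O$. So the definition includes the finite semisimple and fusion $2$-categories of \cite{DR}. We impose no separability or idempotent completeness. By Theorem \ref{thm:functors} and Lemma \ref{lem:cover}, the morphisms $x_!$ with $x\in O$ form a finite $n$-right covering family of $P_n(C)$.

The proof reduces Theorem \ref{thmC} to the following two facts about ordinary linear categories.

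\begin{theorem}[Stefanich \cite{Ste2}]\label{thm:stefanich}
Every $2$-dualizable $\kk$-linear cocomplete category is equivalent to $\Vect^r$ for some finite $r$.
\end{theorem}

\begin{theorem}[Ostrik \cite{Ost}, Etingof--Nikshych--Ostrik {\cite[Theorem 2.18]{ENO}}]\label{thm:ENO}
Every finite semisimple module category over a multifusion category $\D_0$ over $\kk$ is the category of modules over an algebra $\Lambda$ in $\D_0$. For such an algebra, the category of $\Lambda$-bimodules in $\D_0$ is semisimple.
\end{theorem}

\subsection{Atlases of Points}
We say that an atlas is a {\it finite atlas of points} if it is finite and all its domains $Y_i$ are $\one$.

\begin{lemma}\label{lem:two}
Let $g\colon\one\to Z$ be a morphism of $\V_2$ that has a finite atlas of points. Then $\id_g$ is an atomic object of $Z(g,g)$.
\end{lemma}

\begin{proof}
Let $\pi\colon\bigoplus_i\one\to Z$ be the cover given by the atlas. By Lemma \ref{lem:sums}, Example \ref{ex:sets} and Corollary \ref{cor:parity}, the codiagonal $\nabla\colon\bigoplus_i\one\to\one$ is $2$-adjunctible. So
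\[p=\pi\nabla^R\simeq\textstyle\bigoplus_i\pi_i\colon\one\to Z\]
is $2$-right. Its right adjoint $p^R\simeq\prod_i\sigma_i$ is conservative, linear and preserves colimits. By \cite[Proposition 4.8.5.8]{HA}, it identifies $Z$ with the category of right modules in $\V_1$ over the monoidal category $\D=p^Rp$. The object $g$ corresponds to the module $\M=p^Rg$.

The categories $\D\simeq\bigoplus_{i,l}\sigma_i\pi_l$ and $\M\simeq\bigoplus_i\sigma_ig$ are finite sums of $2$-dualizable categories. By Theorem \ref{thm:stefanich} each is a finite power of $\Vect$. Let $\D_0$ and $\M_0$ be their subcategories of objects of finite length. These are exactly the atomic objects.

We claim that $\D_0$ is a multifusion category. The unit of $p$ is the unit $\Vect\to\D$, and its counit is the multiplication $\mu\colon\D\otimes\D\to\D$, regarded as a map of $\D$-bimodules. Both have right adjoints. So $\D_0$ contains the unit and is closed under the tensor product.

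For $d\in\D_0$, left multiplication by $d$ is the composite of $d\otimes\id\colon\D\to\D\otimes\D$ with $\mu$. Both have right adjoints as maps of right $\D$-modules. So $d$ has a dual on one side, and by symmetry it has one on the other. These duals are atomic because the unit is. This proves the claim.

The objects of $\D_0$ act on $\M$ by functors with colimit-preserving right adjoints, so they preserve $\M_0$. Choose an algebra $\Lambda$ for $\M_0$ as in Theorem \ref{thm:ENO}. Then $\M$ is the category of $\Lambda$-modules in $\D$, and $Z(g,g)$ is the category of $\Lambda$-bimodules in $\D$, with $\id_g$ corresponding to $\Lambda$.

By Theorem \ref{thm:ENO} the surjection of bimodules $\Lambda\otimes\Lambda\to\Lambda$ splits. The bimodule $\Lambda\otimes\Lambda$ is atomic, since it corepresents $\D(\one,-)$. So its retract $\Lambda$ is atomic as well.
\end{proof}

\subsection{Full Dualizability}

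\begin{theorem}\label{thm:fusion}
Let $n\geq1$ and let $C$ be a finite semisimple $n$-category over $\kk$. Then $P_n(C)$ is $(n+1)$-dualizable.
\end{theorem}

\begin{proof}
For $n=1$ this is Example \ref{ex:sets}. Let $n\geq2$ and assume the theorem in all smaller dimensions. By Theorem \ref{thm:full} we only have to show that $C$ is smooth. By Lemma \ref{lem:two} it suffices to find a finite atlas of points for $g_2$.

We need one observation. Let $B$ be a finite semisimple $j$-category with $j\geq2$, and let $O$ be as in Definition \ref{def:fss}. Then the representables at the objects in $O\times O$ form a finite $j$-right covering family of $P_j(B\otimes B^{\op})\simeq[P_j(B),P_j(B)]$. Indeed, their right adjoints are the functors $M\mapsto y^*Mx_!$ with $x,y\in O$, and these are jointly conservative by Lemma \ref{lem:cover}. They take the identity to the objects $P_{j-1}(B(y,x))$.

We now show by descending induction on $j=n,\dots,2$ that $g_j$ has a finite atlas of points whose components have the form $h_i\simeq P_{j-1}(B_i)$, with each $B_i$ a finite semisimple $(j-1)$-category. For $j=n$ we use the observation with $B=C$. The resulting family is an atlas because the objects $P_{n-1}(C(x,y))$ are $n$-dualizable.

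Suppose that we have such an atlas for $g_j$, where $j\geq3$. Lemma \ref{lem:atlas} gives a finite atlas
\[\pi_i'\colon h_i^Rh_i\simeq P_{j-1}(B_i\otimes B_i^{\op})\to\Z_{j-1}\]
for $g_{j-1}$, whose components are the coevaluations of the $P_{j-1}(B_i)$. Let $\rho_{ia}\colon\one\to h_i^Rh_i$ be the finite $(j-1)$-right covering families given by the observation. The object $h_i^Rh_i$ is $j$-dualizable, so the $\rho_{ia}$ are $(j-1)$-adjunctible by Corollary \ref{cor:parity}.

The composites $\pi_i'\rho_{ia}$ form a finite $(j-1)$-right covering family of $\Z_{j-1}$. The morphisms $\rho_{ia}^R\sigma_i'\pi_l'\rho_{lb}$ and $\rho_{ia}^R\sigma_i'g_{j-1}$ are composites of $(j-1)$-adjunctible morphisms, so this family is an atlas. Its components are $P_{j-2}$ of mapping categories of the $B_i$, which are finite semisimple. This completes the induction.
\end{proof}

The delooping $BC$ of a multifusion $n$-category $C$ has one object and is a finite semisimple $(n+1)$-category. The same applies to iterated deloopings, which gives the following result.

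\begin{corollary}\label{cor:fusion}
Let $C$ be a multifusion $n$-category over $\kk$. Then $P_{n+1}(BC)$ is $(n+2)$-dualizable. If $C$ is $\bE_k$-monoidal with $k\geq1$, then $P_{n+k}(B^kC)$ is $(n+k+1)$-dualizable.
\end{corollary}

\section{Examples and a Counter-Example}\label{sec:examples}
In this section we return to a general $\V$ and spell out some special cases.

\subsection{Monoidal Higher Categories}
An $\bE_k$-monoidal $\V$-$m$-category $C$ has a $k$-fold delooping $B^kC$, which is a $\V$-$(k+m)$-category \cite{GH}. The object $P_{k+m}(B^kC)$ is obtained from $P_m(C)$ by passing to modules $k$ times, and so it represents the Morita class of $C$. For $k,m\geq1$, the delooping has adjoints if and only if $C$ has adjoints and all objects of $C$ have both duals. For $m=0$ there is no condition. So Theorem \ref{thm:objects} has the following consequence.

\begin{corollary}\label{cor:Ek}
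Let $C$ be an $\bE_k$-monoidal $\V$-$m$-category with duals and adjoints. Then $P_{k+m}(B^kC)$ is $(k+m)$-dualizable.
\end{corollary}

For $m=0$ this is the analogue in $\V_k$ of the theorem of \cite{GS}, and for $m=1$ and $k\leq2$ it is the analogue of the theorems of \cite{BJS}. It also says, for instance, that every braided monoidal $2$-category with duals and adjoints, enriched over chain complexes or spectra, is $4$-dualizable.

\subsection{Coming back to Fibrations}
Let $\V$ be the category of spaces and let $C$ be an $n$-category with adjoints. The Grothendieck construction of \cite{Ras} identifies an $(\infty,n-1)$-coCartesian fibration over $C$ with a functor from $C$ to $(n-1)$-categories. Composing with $P_{n-1}$ gives a morphism $P_n(C)\to\one$ whose values are the presheaves on the fibers. Theorems \ref{thm:bimodules} and \ref{thm:objects} now give a fiber-wise criterion.

\begin{corollary}
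If the fibers of a coCartesian fibration over $C$ are $\kappa$-small and have adjoints, then the associated morphism $P_n(C)\to\one$ is $(n-1)$-adjunctible.
\end{corollary}

Applied to the twisted arrow fibration over $C^{\op}\times C$, this construction gives the evaluation of $P_n(C)$. Granting the cobordism hypothesis with singularities \cite[Section 4.3]{LurTFT}, $C$ defines an $n$-dimensional framed field theory, and every fibration as in the corollary defines a boundary condition for it.

\subsection{The Role of Adjoints}
Finally, we show that Theorem \ref{thm:objects} fails without adjoints.

\begin{example}
Let $\V$ be the category of spaces, and regard the poset $\{0<1\}$ as a $2$-category $C$. Then $P_2(C)$ is the category of arrows $M_1\to M_0$ in $\PR$. The morphism $0_!$ has a right adjoint. If $P_2(C)$ were $2$-dualizable, then $0_!$ would be $1$-adjunctible by Corollary \ref{cor:parity}, and so all its iterated right adjoints would preserve colimits. These adjoints are
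\[0_!\dashv0^*\dashv1_!\dashv1^*\dashv\big(Z\mapsto(Z\to0)\big)\dashv\mathrm{fib},\]
where $0$ is the zero object of $\PR$ and $\mathrm{fib}$ takes an arrow to its fiber.

The arrows $0\to Z$ and $\id_Z$ have fiber $0$. The cofiber of the evident map from the first to the second is $Z\to0$, which has fiber $Z$. So $\mathrm{fib}$ does not preserve colimits, and $P_2(C)$ is not $2$-dualizable.
\end{example}

\section{What Remains Open?}\label{sec:next}
We close with some problems that these results leave open.

\begin{enumerate}
\item {\bf A Geometric Description:} Our field theories exist only through the cobordism hypothesis. One would like to construct them directly and to identify their values with skein categories or factorization homology \cite{MW,AF}.

\item {\bf Orientations:} The theories are framed. We have not determined which structures on $C$ make $P_n(C)$ a homotopy fixed point for $SO(n)$.

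\item {\bf Other Morita Categories:} We have worked in $\V_n$ throughout, whereas \cite{GS,BJS,Dec} use Morita categories built from algebras and bimodules. We have not proved a comparison between these targets.

\item {\bf Invertibility:} Theorem \ref{thm:full} should have a counterpart that characterizes when $P_n(C)$ is invertible, extending the results of \cite{BJSS}.

\item {\bf A Converse:} Theorem \ref{thm:stefanich} is a converse to Theorem \ref{thm:fusion} for $n=1$. We do not know whether every $(n+1)$-dualizable object of $\Vect_n$ comes from a finite semisimple $n$-category.
\end{enumerate}

\end{document}
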